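\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\XX}{\mathcal X}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathbf 1}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Stability of self-similar blow-up and a second critical mass\\ for a Patlak-Keller-Segel model with degenerate diffusion}
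\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe how solutions blow up in the parabolic-elliptic Patlak-Keller-Segel system with critical porous medium diffusion in dimension $d\ge3$. The radially non-increasing self-similar profiles form a curve, parametrised by their mass $a\in(M_c,M_2]$, where $M_c$ is the critical mass. We prove that blow-up with a profile on this curve is stable under all small perturbations of the initial datum, with no symmetry assumption. It occurs for every radially non-increasing datum of super-critical mass, and for every blowing-up solution, radial or not, whose mass is close to $M_c$. In all these cases the collapsing mass is larger than $M_c$ and depends continuously on the datum. It saturates at the second threshold: on a non-empty open set of data it is exactly $M_2$.
\end{abstract}

\section{Introduction}

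The subject of this paper is the formation of singularities in the Patlak-Keller-Segel system with critical non-linear diffusion,
\begin{equation}\label{ks}
\partial_tu=\dv\left[\nabla u^m-u\,\nabla(\K*u)\right],\qquad u(0)=u_0,\qquad m=\frac{2(d-1)}d,
\end{equation}
posed in $\R^d$, $d\ge3$. Here $\K(x)=|x|^{2-d}/((d-2)\sigma_d)$ is the Newtonian kernel and $\sigma_d=|\mathbb S^{d-1}|$. Initial data are taken in the cone $\XX$ of non-negative functions of $L^1\cap L^\infty(\R^d)$, with the topology of that space. We write $T$ for the maximal existence time and $M=\|u_0\|_1$ for the mass. The mass is conserved, and is unchanged by the symmetry $u\mapsto\lambda^du(\lambda^dt,\lambda x)$ of \eqref{ks}.

The free energy
\[
\F[v]=\frac1{m-1}\int|v|^m-\frac12\int v\,\K*v
\]
does not increase along the flow. Blanchet, Carrillo and Lauren\c cot \cite{BCL} identified the critical mass $M_c$ through the sharp inequality
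\begin{equation}\label{vhls}
\F[v]\ge\frac1{m-1}\Big(1-\big(\|v\|_1/M_c\big)^{2/d}\Big)\|v\|_m^m .
\end{equation}
They showed that the non-negative functions of mass $M_c$ and zero free energy are the translates and dilates of one compactly supported stationary solution. They also proved that solutions are global for $M\le M_c$ and blow up if their free energy is negative. Radial solutions blow up whenever $M>M_c$, see \cite{BK}.

These results do not say what the singularity looks like. For the classical system in the plane, the stable blow-up is faster than self-similar and concentrates exactly the critical mass $8\pi$; see \cite{RS,CGMN}, and \cite{BC} for the classification of radial solutions. A similar quantisation has been investigated for \eqref{ks} in the series of papers starting with \cite{ST}, and the computations in \cite{YB} suggested a nearly self-similar collapse of a fixed amount of mass. On the other hand, Blanchet and Lauren\c cot \cite{BL} constructed exact solutions
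\begin{equation}\label{ss}
u(t,x)=\frac1{\ell(t)^d}\,\Phi\Big(\frac x{\ell(t)}\Big),\qquad \ell(t):=\big(d\,(T-t)\big)^{1/d},
\end{equation}
with $\Phi$ radially non-increasing and compactly supported, for all masses in a bounded interval $(M_c,M_2]$. In dimension three these are the profiles of the collapsing stellar cores of Goldreich and Weber \cite{GW}. Their stability is listed as an open question in \cite{B}. To our knowledge it was not known whether they attract any open set of data, even among radial functions.

We shall see in Proposition~\ref{prop:prof} that there is exactly one such profile $\Phi_a$ for each mass $a\in(M_c,M_2]$.

\begin{definition}[Self-similar collapse]\label{def:col}
A solution to \eqref{ks} \emph{collapses self-similarly with mass} $a\in(M_c,M_2]$ if $T<\infty$ and there is $x_*\in\R^d$ such that
\begin{equation}\label{conv}
\lim_{t\to T}\ \big\|\ell(t)^d\,u\big(t,x_*+\ell(t)\,\cdot\big)-\Phi_a\big\|_{L^\infty(\R^d)}=0 .
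\end{equation}
We denote by $\OO\subset\XX$ the set of initial data for which this holds with some $a$.
\end{definition}

In this situation $u(t)$ converges as $t\to T$ to a measure whose only atom is $a\,\delta_{x_*}$, see Lemma~\ref{lem:atom}. Our results, valid in every dimension $d\ge3$, are the following.

\begin{itemize}
\item \emph{Stability.} The set $\OO$ is open in $\XX$, and $T$, $x_*$ and $a$ are continuous functions on $\OO$. This covers the whole curve of profiles, including its end point. See Theorem~\ref{thm:stab}.

\item \emph{Universality.} There is $M_1>M_c$ such that every solution of mass less than $M_1$ which blows up does so according to \eqref{conv}, see Theorem~\ref{thm:near}. No symmetry is assumed. The set $\OO$ also contains every radially non-increasing datum of mass $M>M_c$, however large, and hence a neighbourhood of it. See Theorem~\ref{thm:rad}.

\item \emph{Collapse of mass $a<M_2$.} The convergence \eqref{conv} holds at the rate of a power of $T-t$, and the density stays bounded outside the shrinking core. See Theorem~\ref{thm:rate}.

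\item \emph{Collapse of mass $M_2$.} On a non-empty open subset of $\XX$ the collapsing mass is exactly $M_2$, see Theorem~\ref{thm:quant}. If $u_0$ is a multiple of the characteristic function of a ball and $M>M_c$, then $a=\min\{M,M_2\}$, see Theorem~\ref{thm:rad}.
\end{itemize}

Thus the dynamics does exhibit a quantised mass, but it is $M_2$ rather than $M_c$. The constant $M_1$ is obtained by compactness, and we do not classify the singularities of arbitrary non-symmetric data of large mass.

The two regimes are explained by the drift in self-similar variables. It points inwards inside a certain sphere and outwards beyond it. For $a<M_2$ the profile is supported strictly inside this sphere, and a moat separates the core from the rest of the solution. For $a=M_2$ the support fills the sphere and any excess of mass flows out. We treat both cases with a single relative energy, in which the potential is flattened outside the sphere. The outflow then contributes to the dissipation, and its feedback on the core is super-linear because $m<2$.

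Several of our tools are classical. The combination of modulation and coercivity goes back to Weinstein \cite{W}, and Theorem~\ref{thm:near} is modelled on the results of Merle and Rapha\"el \cite{MR} for the critical Schr\"odinger equation. Lemma~\ref{lem:ode} follows the method of Kwong \cite{Kw}. The last section uses the energy in self-similar variables as in Giga and Kohn \cite{GK}, the mass comparison of \cite{KY,BK}, and the lap number argument \cite{Ma}.

The paper proceeds as follows. Section~\ref{sec:pre} collects the known facts that we use. In Section~\ref{sec:prof} we classify the profiles and study the free energy near them. Stability and the quantisation at $M_2$ are proved in Section~\ref{sec:stab}. Section~\ref{sec:moat} deals with collapses of mass less than $M_2$ and with slightly super-critical data, and Section~\ref{sec:rad} with radially non-increasing solutions.

\section{Basic properties of solutions}\label{sec:pre}

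We put $n=1/(m-1)=d/(d-2)$ and $U(\rho)=\rho^m/(m-1)$. The pressure of a density $\rho$ is $p=p(\rho)=U'(\rho)$, so that
\[
\rho=f(p),\qquad f(p):=\Big(\frac{m-1}m\,p_+\Big)^n .
\]
Since $n>1$, the function $f$ is convex and of class $C^1$. The exponent conjugate to $m$ is $n+1=(2d-2)/(d-2)$.

\step{(P1) Well-posedness} \cite{BRB}. For $u_0\in\XX$ there is a unique maximal weak solution $u\in C([0,T);L^1)$ which is bounded on $[0,t]\times\R^d$ for all $t<T$. It conserves mass and satisfies $\F[u(t)]\le\F[u_0]$. If $T<\infty$, it is unbounded. As $\frac{\dd}{\dd t}\|u\|_q^q\le(q-1)\|u\|_{q+1}^{q+1}$ for all $q>1$, the norm $\|u\|_\infty$ grows at most like a solution to $N'=N^2$. In particular $\|u(t)\|_\infty\ge1/(T-t)$.

\step{(P2) H\"older estimate} \cite[Theorem~A]{HZ}. A bounded non-negative weak solution to $\partial_tu=\Delta u^m-\dv(u\,\mathbf b)$ in $(-1,0]\times B_1$, with $\mathbf b$ bounded, is H\"older continuous in $(-1/4,0]\times B_{1/2}$. The exponent and the norm depend only on $d$ and on bounds for $u$ and $\mathbf b$. We use this for \eqref{ks} together with the scaling invariance and
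\begin{equation}\label{field}
\|\nabla\K*v\|_\infty\le C\,\|v\|_1^{1/d}\,\|v\|_\infty^{(d-1)/d}.
\end{equation}

\step{(P3) Continuous dependence.} Let $u_{0,k}\to u_0$ in $L^1$, with $u_{0,k}$ bounded in $L^\infty$. Then, for $0<t_1<t_2<T$, the solutions $u_k$ exist on $[0,t_2]$ for large $k$ and converge to $u$ in $C([t_1,t_2];L^1\cap L^\infty)$. Indeed, on a time interval determined by the $L^\infty$-bound, (P2) gives compactness, uniqueness identifies the limit, and conservation of mass makes the convergence global in space. One then iterates.

\step{(P4) Positivity set.} Where $u>0$ the equation is uniformly parabolic with continuous coefficients. Hence $u\in W^{2,1}_{q,\rm loc}$ there for all $q<\infty$, and the maximum principle can be applied at points of contact with a smooth function. With $\DD=\partial_t+\nabla(\K*u)\cdot\nabla$, the pressure solves
\begin{equation}\label{pres}
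\mathcal Np:=\DD p-(m-1)\,p\,\big(\Delta p+f(p)\big)-|\nabla p|^2=0 .
\end{equation}
The energy computations below are justified as usual, by testing with functions of $(u-\kappa)_+$ and letting $\kappa\to0$. In particular $u^{m-1/2}\in L^2_{\rm loc}([0,T);H^1)$.

\begin{lemma}[Mass of the collapse]\label{lem:atom}
Assume that $T<\infty$ and $\|u(t)\|_\infty\le C/(T-t)$. Then $u(t)$ converges weakly to a measure $\mu_T$ as $t\to T$, and for $\psi\in C_c^2(\R^d)$
\begin{equation}\label{atom}
\Big|\int\psi\dd\mu_T-\int\psi\,u(t)\Big|\le C\,\|D^2\psi\|_\infty\,\ell(t)^2 .
\end{equation}
If \eqref{conv} holds, the only atom of $\mu_T$ is $a\,\delta_{x_*}$.
\end{lemma}

\begin{proof}
Symmetrising the interaction term gives
\[
\Big|\frac{\dd}{\dd t}\int\psi\,u\Big|\le C\|D^2\psi\|_\infty\int(u^m+u\,\K*u)\le C\|D^2\psi\|_\infty(T-t)^{2/d-1},
\]
whence \eqref{atom}. For the last claim take $\psi=\chi((x-x_0)/(L\ell(t)))$ with a cut-off function $\chi$, and let first $t\to T$ and then $L\to\infty$.
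\end{proof}

\section{Self-similar profiles}\label{sec:prof}

\subsection{Classification}

A \emph{profile with parameter} $\beta\ge0$ is a continuous, integrable, radially non-increasing function $\Phi\not\equiv0$ such that $p(\Phi)-\K*\Phi-\beta|y|^2/2$ is constant on $\{\Phi>0\}$. The profiles in \eqref{ss} are those with $\beta=1$, and the dilation $\lambda^d\Phi(\lambda\,\cdot)$ changes $\beta$ into $\lambda^d\beta$. On $\{\Phi>0\}$ the function $h=p(\Phi)$ solves
\begin{equation}\label{ode}
h''+\frac{d-1}r\,h'+f(h)=d\beta,\qquad h(0)=\alpha>0,\quad h'(0)=0 .
\end{equation}
If $\beta>0$ it has a zero, since otherwise $h\to0$ and $\Delta h\to d\beta$ at infinity. Conversely, by the next lemma, a solution to \eqref{ode} with a first zero $R$ gives the profile $f(h)\un_{B_R}$. We put $L=-\Delta-f'(h)$ and $z=\partial_\alpha h$, so that $Lz=0$ and $z(0)=1$.

\begin{lemma}[Linearised equation]\label{lem:ode}
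Let $\beta\ge0$ and let the solution $h$ to \eqref{ode} have a first zero $R$. Then $h'<0$ on $(0,R)$. The function $z$ has exactly one zero $r_1$ in $(0,R]$, and $r_1<R$. If $\beta>0$, then $z'(R)>0$.
\end{lemma}

\begin{proof}
Let $G(h)=hf(h)/(n+1)$. The energy $h'^2/2+G(h)-d\beta h$ is non-increasing, hence non-negative on $[0,R]$. At a critical point in $[0,R)$ we therefore have $f(h)>d\beta$, so that this point is a strict local maximum. This proves that $h'<0$ on $(0,R)$.

\step{Step 1 - The function $\theta=-rh'/h$ is increasing.} The function
\[
P=r^dh'^2+(d-2)r^{d-1}hh'+2r^d\big(G(h)-d\beta h\big)
\]
satisfies $P'=r^{d-1}h\big(\frac{d-2}{d-1}f(h)-(d+2)d\beta\big)$, which changes sign at most once, from positive to negative. As $P(0)=0\le P(R)$, we have $P\ge0$. Consequently
\[
r^{d-1}h^2\theta'=P+r^d\big(hf(h)-2G(h)+d\beta h\big)>0 .
\]

\step{Step 2 - Zeros of $z$.} For $v_\gamma=rh'+\gamma h=(\gamma-\theta)h$ we compute
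\[
Lv_\gamma=\big(2-\gamma(n-1)\big)f(h)-(2+\gamma)\,d\beta,\qquad
\int_0^rz\,Lv_\gamma\,s^{d-1}\dd s=r^{d-1}(v_\gamma z'-zv_\gamma').
\]
If $\beta=0$, then $z$ is a multiple of $v_{d-2}$, and the claim follows from Step 1. Let $\beta>0$. Taking $\gamma=d-2$ and $r=R$ and integrating by parts, we find
\[
d\beta\int_0^Rr^dz'\dd r=R^dh'(R)\,z'(R).
\]
It is thus impossible that $z'<0$ throughout $(0,R)$. Since $(r^{d-1}z')'=-r^{d-1}f'(h)z$, the function $z$ has a first zero $r_1<R$.

Assume that it has a second zero $r_2\le R$. Choose $\gamma\in(-2,d-2)$ such that $Lv_\gamma$ vanishes at $r_1$. Then $z\,Lv_\gamma>0$ on $(0,r_2)\setminus\{r_1\}$, so that $v_\gamma z'>0$ at $r_1$ and at $r_2$. This means that $v_\gamma(r_1)<0<v_\gamma(r_2)$, which contradicts Step 1 if $r_2<R$, and $v_\gamma(R)\le0$ if $r_2=R$.

Finally, $r^{d-1}z'$ decreases on $(0,r_1)$ and increases on $(r_1,R)$. If $z'(R)\le0$ we would have $z'<0$ on $(0,R)$, which we have excluded.
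\end{proof}

\begin{proposition}[The curve of profiles]\label{prop:prof}
There is $M_2>M_c$ such that a profile with parameter $1$ and mass $a$ exists if and only if $a\in(M_c,M_2]$. This profile $\Phi_a$ is unique, and $\Phi_a(0)$ is decreasing in $a$. The derivative of its pressure at the edge of the support is negative for $a<M_2$ and zero for $a=M_2$. As $a\to M_c$, the support shrinks to a point and a dilate of $\Phi_a$ converges to the stationary solution of mass $M_c$.
\end{proposition}

\begin{proof}
The existence part is due to \cite{BL}; we give the whole argument because we need the monotonicity. Let $\beta=1$ and let $\mathcal A$ be the set of $\alpha$ for which $h$ has a zero. The function $\alpha^{-1}h(\alpha^{-1/(d-2)}r)$ solves \eqref{ode} with initial value $1$ and parameter $\alpha^{-n}$. As $\alpha\to\infty$ it converges to the solution with parameter $0$, which has a transversal zero and is the pressure of a stationary solution of mass $M_c$, see \cite{BCL}. So $\mathcal A$ contains all large $\alpha$, and the mass tends to $M_c$ as $\alpha\to\infty$.

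The set $\mathcal A$ lies in $\{f(\alpha)\ge d\}$ and is closed. Otherwise a limit solution would be positive, non-increasing and of non-negative energy on $[0,\infty)$. It would converge to the root of $f(h)=d$, where the energy is negative.

If $\alpha\in\mathcal A$ and $h'(R)<0$, then $\alpha$ is interior to $\mathcal A$. If $h'(R)=0$, then $h''(R)=d$, and $z(R)<0$ by Lemma~\ref{lem:ode}. For slightly larger $\alpha$ the solution then has a transversal zero. For slightly smaller $\alpha$ it has a positive local minimum before any zero, and so has no zero by Lemma~\ref{lem:ode}. Hence $\mathcal A=[\alpha_*,\infty)$, and $h'(R)=0$ only for $\alpha=\alpha_*$. Lastly,
\[
\frac{\dd}{\dd\alpha}\int_{B_R}f(h)=\int_{B_R}f'(h)\,z=-\sigma_dR^{d-1}z'(R)<0\quad\mbox{on }[\alpha_*,\infty).
\]
The mass is thus a decreasing diffeomorphism from $[\alpha_*,\infty)$ onto an interval $(M_c,M_2]$.
\end{proof}

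It is convenient to change the normalisation. For $a\in[M_c,M_2]$, let $\Psi_a$ be the profile of mass $a$ with $\int|y|^2\Psi_a=1$. Let $\beta_a$ be its parameter and $R_a$ the radius of its support. Then $\beta_{M_c}=0$, and $\Phi_a=\beta_a^{-1}\Psi_a(\beta_a^{-1/d}\,\cdot)$ for $a>M_c$. Multiplying the profile equation by $y\Psi_a$ gives
\begin{equation}\label{vir}
\beta_a=-(d-2)\,\F[\Psi_a].
\end{equation}
We define on the whole space
\[
h_a=\K*\Psi_a+\beta_a\frac{|y|^2}2-c_a,
\]
with the constant $c_a$ chosen so that $h_a=p(\Psi_a)$ in $B_{R_a}$. This function is decreasing up to the radius
\[
r_a=\Big(\frac a{\sigma_d\beta_a}\Big)^{1/d}\in[R_a,\infty]
\]
and increasing afterwards. For $a>M_c$ we have $h_a''(r_a)=d\beta_a$, and we set $H_a=-h_a(r_a)$. If $a<M_2$, then $r_a>R_a$ and $H_a>0$, while $r_{M_2}=R_{M_2}$ and $H_{M_2}=0$. By the above proof, $\Psi_a$ and $h_a$ are continuous with respect to $a\in[M_c,M_2]$. Moreover $\Psi_a$, $h_a$, $\beta_a$ and $r_a$ are of class $C^1$ with respect to $a\in(M_c,M_2]$, locally uniformly in $y$.

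\subsection{The free energy near a profile}

Let $\PP$ be the span of $1,y_1,\dots,y_d,|y|^2$. We write $g\perp\PP$ if $\int g\pi=0$ for all $\pi\in\PP$. Given $a$, we put $W=f'(p(\Psi_a))$. For $g$ supported in $\overline B_{R_a}$ with $\int g^2/W<\infty$, we define
\[
\QQ(g)=\int\frac{g^2}W-\int g\,\K*g .
\]

\begin{lemma}[Non-degeneracy]\label{lem:nondeg}
Let $a\in[M_c,M_2]$. If $g\perp\PP$ and $g\ne0$, then $\QQ(g)>0$.
\end{lemma}

\begin{proof}
We drop the index $a$. Suppose that $\tilde g\ne0$ has zero mean and $\QQ(\tilde g)\le0$, and let $\psi$ be $\K*\tilde g$ plus any constant. Then $\|\nabla\psi\|_2^2=\int\tilde g\psi\le\|\nabla\psi\|_2(\int W\psi^2)^{1/2}$, that is,
\begin{equation}\label{neg}
0<\int|\nabla\psi|^2\le\int W\psi^2 .
\end{equation}
The form $\QQ$ and the constraints split along spherical harmonics. We may thus assume for contradiction that $\QQ(g)\le0$, where $g\perp\PP$ is a radial function times a spherical harmonic of degree $j$. Let $L_j=-\partial_r^2-\frac{d-1}r\partial_r+\frac{j(j+d-2)}{r^2}-W$.

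\step{Case $j\ge2$ -} Let $\phi=\K*\Psi$ and $v=\phi''-\phi'/r$. Then $v(r)$ is the mean of $\Psi$ over $B_r$ minus $\Psi(r)$, so that $v>0$ on $(0,\infty)$. Applying $\partial_1\partial_2$ to $-\Delta\phi=\Psi$ gives
\[
L_2v=f''(h)\,h'^2\,\un_{(0,R)} .
\]
The right-hand side is integrable, and positive on $(0,R)$. Thus $v$ is a positive supersolution for $L_j$, strict on $(0,R)$. This contradicts \eqref{neg} with $\tilde g=g$.

\medskip
In the other two cases we use the symmetry modes $g_1=\partial_1\Psi$ and $g_0=\dv(y\Psi)=W(rh'+(d-2)h)$. In $B_R$ they satisfy
\[
\frac{g_1}W-\K*g_1=\beta y_1,\qquad\frac{g_0}W-\K*g_0=\frac{d\beta}2|y|^2+{\rm const}.
\]
They are therefore $\QQ$-orthogonal to $g$, and $\QQ(g_1)=-\beta a$, $\QQ(g_0)=-d\beta$. Neither is orthogonal to $\PP$. Hence $\QQ\le0$ on the two-dimensional space spanned by $g$ and $g_j$, where for $j=1$ we have rotated the harmonic to $y_1/r$. Note that the functions $\psi$ below are $C^1$ in $r>0$.

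\step{Case $j=1$ -} Choose $\tilde g\ne0$ in this space such that $\psi=\K*\tilde g$ vanishes at $r=R$, and hence for $r\ge R$. Since $-h'$ is a positive solution to $L_1v=0$ on $(0,R)$, \eqref{neg} forces the radial part of $\psi$ to be a non-zero multiple of $h'$ there. But $h'(R)$ and $h''(R-)$ do not both vanish, so $\psi$ is not $C^1$ at $R$.

\step{Case $j=0$ -} Choose $\tilde g\ne0$ and the additive constant such that $\psi(r_1)=\psi(R)=0$, with $r_1$ as in Lemma~\ref{lem:ode}. As $|z|$ is a positive solution to $L_0v=0$ on $(0,r_1)$ and on $(r_1,R]$, \eqref{neg} forces $\psi$ to be a multiple of $z$ on each of these intervals. The second multiple is zero because $z(R)\ne0$. So is the first, because $\psi$ is $C^1$ at $r_1$. This contradicts \eqref{neg}.
\end{proof}

We now turn this into non-linear inequalities which are uniform up to both ends of the curve. Fix $a_0\in[M_c,M_2]$ and let $a\in[M_c,M_2]$ be close to $a_0$. Let $B=B_{R^*}$, where either $R^*=r_a$ (if $a_0>M_c$) or $R^*$ is a fixed number in $(R_{a_0},r_{a_0})$ (if $a_0<M_2$). For a continuous function $\rho\ge0$ with pressure $p$, and for $\pi=\tilde\beta|y|^2/2+b\cdot y$, we put
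\begin{gather*}
g=(\rho-\Psi_a)\un_B,\qquad e=U(\rho)-U(\Psi_a)-p(\Psi_a)(\rho-\Psi_a),\qquad\E=\int_Be,\\
\Lambda=\Big|\int g\Big|+\Big|\int y\,g\Big|+\Big|\int|y|^2g\Big|,\qquad D_B=\int_B\rho\,\big|\nabla(p-h_a-\K*g-\pi)\big|^2 .
\end{gather*}

\begin{proposition}[Coercivity and Poincar\'e inequality]\label{prop:ineq}
There are $c,C>0$ such that, if $|a-a_0|+\|g\|_\infty$ is small enough, then
\begin{equation}\label{coer}
c\,\|g\|_2^2\le\E,\qquad\tfrac12\|\nabla\K*g\|_2^2\le(1-c)\,\E+C\Lambda^2 .
\end{equation}
If moreover $\rho^{m-1/2}\in H^1(B)$, then
\begin{equation}\label{poin}
\E+\int_{B\setminus B_{R_a}}(R^*-|y|)^2\rho+|\tilde\beta|^2+|b|^2\le C\,(D_B+\Lambda^2).
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1 - Coercivity.} As $U''(\rho)=1/f'(p)$, for each $\kappa>0$ we have $e\ge g^2/(2(W+\kappa))$ in $B$ once $\|g\|_\infty$ is small. This gives the first inequality. If the second one failed, there would be a sequence with $a\to a_0$ and $\|g\|_\infty\to0$ along which $\Lambda^2/\E\to0$ and $\liminf\frac12\|\nabla\K*g\|_2^2/\E\ge1$. A subsequence of $g/\sqrt\E$ converges weakly in $L^2(B)$ to some $\bar g\perp\PP$, and the gradients of the potentials converge strongly in $L^2$. Then $\int\bar g^2/W\le2\le\int\bar g\,\K*\bar g$, which contradicts Lemma~\ref{lem:nondeg}.

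\step{Step 2 - A Hardy inequality.} Write $h=h_a$, $R=R_a$, $\nu=p-h$ and $x=R^*-|y|$. We claim that
\begin{equation}\label{hardy}
\E+\int_{B\setminus B_R}x^2\rho\le C\int_B\rho\,|\nabla\nu|^2+C\int_{B_{3R/4}}g^2 .
\end{equation}
We work along a ray, with $x$ as the variable. Since $h'<0$ on $(0,r_a)$ and $h''(r_a)=d\beta_a$, we have, uniformly in $a$,
\[
h_x\ge c\,x\quad\mbox{and}\quad h_x\ge c\sqrt{h_+}\qquad\mbox{for }R/2\le|y|\le R^*.
\]
Note that $e=\int_{h_+}^pf'(\sigma)(\sigma-h_+)\dd\sigma$ is comparable to $\max\{p,h_+\}^{n-1}(p-h_+)^2$.

On the set $\{p>h_+\}$ let $\Theta=x\,e$ and $q=p^{n-2}(p-h_+)^2$. Then
\[
\Theta_x=e+x\,f'(p)(p-h_+)\,\nu_x+x\,h_x\Big[f'(p)(p-h_+)-\big(f(p)-f(h)\big)\un_{\{h>0\}}\Big].
\]
The bracket is at least $cq$, and the second term is at most $Cx\sqrt{q\rho}\,|\nu_x|$ in modulus. Hence $\Theta_x\ge e+c\,x^2q-C\rho\,\nu_x^2$. Outside $B_R$, $q$ is a constant multiple of $\rho$.

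On the set $\{p<h\}$ let $\Theta=h^{-1/2}J$, where $J=\int_p^hf(\sigma)(h-\sigma)\dd\sigma$. We have $J\le h\,e$ and $J_x=\rho\,\nu\,\nu_x+h_x\,e$. As $\rho\,\nu^2\le Ch\,e$ on this set,
\[
\Theta_x\ge\tfrac12h^{-1/2}h_x\,e-h^{-1/2}\rho\,|\nu\,\nu_x|\ge c\,e-C\rho\,\nu_x^2 .
\]

Let $\Theta=0$ where $p=h_+$. On almost every ray $\Theta$ is absolutely continuous, and it vanishes at $x=0$. We integrate from $x=0$ to a point with $R/2<|y|<3R/4$, where $\Theta\le Cg^2$. We then average over this point and over the rays. Since $e\le Cg^2$ in $B_{3R/4}$, we obtain \eqref{hardy}.

\step{Step 3 - Proof of \eqref{poin}.} Let $N^2$ be its left-hand side. Assume that $D_B+\Lambda^2=o(N^2)$ along a sequence with $a\to a_0$ and $\|g\|_\infty\to0$. Up to a subsequence, $\pi/N\to\bar\pi$, and $g/N\rightharpoonup\bar g\perp\PP$ with $\int\bar g^2/W<\infty$. On compact subsets of $B_{R_{a_0}}$ the density $\rho$ is bounded from below, so that $\nu/N$ is bounded in $H^1$. Thus $g/N$ converges strongly in $L^2$ on these sets, and $\bar g/W-\K*\bar g-\bar\pi$ is constant in $B_{R_{a_0}}$. Multiplying by $\bar g$ gives $\QQ(\bar g)=0$. Hence $\bar g=0$, and then $\bar\pi=0$. It follows that $\|\nabla\K*g\|_2=o(N)$ and that the right-hand side of \eqref{hardy} is $o(N^2)$. So $N^2=o(N^2)$, a contradiction.
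\end{proof}

We shall also need to know that the curve cannot be continued by non-symmetric equilibria.

\begin{lemma}[No equilibrium beyond $M_2$]\label{lem:beyond}
Let $R'>R_{M_2}$. Let $\rho\ge0$ be continuous and supported in $\overline B_{R'}$, with $\int y\rho=0$ and $\int|y|^2\rho=1$. Put $V=\K*\rho+\beta|y|^2/2$, and assume that $p(\rho)-V$ is locally constant on $\{\rho>0\}$. If $\|\rho-\Psi_{M_2}\|_\infty+|\beta-\beta_{M_2}|$ is small enough, then $\int\rho\le M_2$.
\end{lemma}

\begin{proof}
On $\{\rho>0\}$ we have $\Delta p=d\beta-\rho$. Each component of this set contains a maximum point of $p$, where $\rho\ge d\beta$. All such points lie in one ball centred at the origin on which $\rho>0$. So $\{\rho>0\}$ is connected, and $p-V$ is constant on it. If $\rho$ is radial, Lemma~\ref{lem:ode} shows that it is a profile, and we are done.

Suppose that a sequence of non-radial $\rho$ converges to $\Psi_{M_2}$, with $\beta\to\beta_{M_2}$. Let $\tilde\rho\ne\rho$ be the image of $\rho$ by a rotation, $\tilde p$ its pressure, $g=\rho-\tilde\rho$ and $\psi=\K*g$. Then $p-\tilde p=\psi$ on the intersection of the two supports. On $\{\tilde\rho=0\}$ the density $\rho$ is small, so that $\Delta p>0$ wherever $p>0$. A positive maximum of $p$ over $\{\tilde\rho=0\}$ is therefore attained on the support of $\tilde\rho$, and $p\le\|\psi\|_\infty$ on that set. The same holds with $\rho$ and $\tilde\rho$ exchanged. As $n>1$, we conclude that $g=W\psi+o(\|\psi\|_\infty)$ uniformly. A subsequence of $g/\|\psi\|_\infty$ then converges to some $\bar g\ne0$ with $\bar g=W\,\K*\bar g$ and $\bar g\perp\PP$. This contradicts Lemma~\ref{lem:nondeg}.
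\end{proof}

\section{Stability}\label{sec:stab}

\subsection{Modulation}

We fix $a_0\in[M_c,M_2]$, an upper bound for the total mass, and a radially non-increasing cut-off function $\eta\in C_c^2(\R^d)$ equal to $1$ near $\overline B_{R_{a_0}}$. Given functions $\lambda(t)>0$ and $X(t)\in\R^d$, we set
\[
\rho(s,y)=\lambda^d\,u(t,X+\lambda y),\qquad\dd s=\lambda^{-d}\dd t,\qquad\beta=-\frac{\lambda_s}\lambda,\qquad b=-\frac{X_s}\lambda .
\]
Then $\frac{\dd}{\dd t}\lambda^d=-d\beta$ and
\begin{equation}\label{mod}
\partial_s\rho=\dv\big[\rho\,\nabla(p-V)\big],\qquad V=\K*\rho+\beta\frac{|y|^2}2+b\cdot y .
\end{equation}
We say that $u$ is \emph{$\delta$-close} on a time interval if $\lambda$ and $X$ can be chosen so that, on this interval,
\begin{equation}\label{orth}
\int\eta\,y\,\rho=0,\qquad\int\eta\,|y|^2\rho=1,\qquad\|\rho-\Psi_{a_0}\|_\infty\le\delta .
\end{equation}
At $\Psi_{a_0}$, the Jacobian of the two constraints with respect to $(X,\log\lambda)$ is diagonal with entries $-a_0$ and $-2$. By the implicit function theorem, as long as some rescaled translate of $u(t)$ is uniformly close to $\Psi_{a_0}$, the constraints hold after a unique small correction of the parameters. These are then $C^1$ functions of time.

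From now on $o(1)$ denotes a quantity which tends to zero with $\delta$. We put $w=\eta\rho$ and $\phi_e=\K*(\rho-w)$, and
\[
\F_\eta=\int\eta\,U(\rho)-\frac12\int w\,\K*w,\qquad D_\eta=\int w\,|\nabla(p-V+\phi_e)|^2,\qquad\gamma_\eta=\int_{\supp\nabla\eta}\rho .
\]

\begin{lemma}[Modulation equations]\label{lem:mod}
If $u$ is $\delta$-close and $\delta$ is small, then
\begin{gather}
|b|\le C\big(\gamma_\eta+\|\nabla\phi_e\|_\infty\big),\qquad|\beta+(d-2)\F_\eta|\le C\Big(\gamma_\eta+\osc_{\supp\eta}\nabla\phi_e\Big),\label{par}\\
\frac{\dd}{\dd s}\F_\eta\le-\frac12D_\eta+C\gamma_\eta+C\int_{\supp\eta}|\nabla\phi_e|^2 .\label{locen}
\end{gather}
In particular $b=o(1)$ and $\beta=\beta_{a_0}+o(1)$. After one unit of the time $s$, $\rho$ is uniformly H\"older continuous in $y\in\R^d$, and in $s$ for bounded $y$.
\end{lemma}

\begin{proof}
We differentiate the constraints with the help of \eqref{mod}. The terms containing derivatives of $\eta$ are $O(\gamma_\eta(1+|\beta|+|b|))$. The remaining ones are
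\[
b\int w+\int w\,\nabla\phi_e\qquad\mbox{and}\qquad2\Big(\beta+(d-2)\F_\eta+\int w\,y\cdot\nabla\phi_e\Big).
\]
Since $\int wy=0$, this gives \eqref{par}. The last assertions follow from \eqref{field}, \eqref{vir} and (P2).

Let $\mu=p-V+\phi_e$. The constraints are constant in time, so that
\[
\frac{\dd}{\dd s}\F_\eta=\int\eta\,\mu\,\partial_s\rho=-D_\eta+\int w\,\nabla\mu\cdot\nabla\phi_e+\int\mu\,(\rho\nabla V-\nabla\rho^m)\cdot\nabla\eta .
\]
Now $p\nabla\rho^m$ is a multiple of $\nabla\rho^{2m-1}$, and $\mu-p$ is bounded in $C^1(\supp\eta)$. An integration by parts shows that the last integral is $O(\gamma_\eta)$, whence \eqref{locen}.
\end{proof}

\subsection{A Lyapunov functional}

In the rest of this section $a_0\in(M_c,M_2]$, so that $\beta\ge\beta_{a_0}/2>0$. Fix $R_2>R_1>r_{a_0}$ and take $\eta=1$ on $B_{R_2}$. Let $\zeta$ be a smooth, radial, positive superharmonic function, equal to $1$ on $B_{R_1}$ and to a multiple of $|y|^{2-d}$ outside $B_{R_2}$. We measure the mass of the core and its excess over $M_2$ by
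\[
A(s)=\int\zeta\rho,\qquad a(s)=\min\{A,M_2\},\qquad\eps(s)=(A-M_2)_+ .
\]
Then $A=a_0+o(1)$. We compare $\rho$ with $\Psi_a$, where $a=a(s)$, using the flattened potential
\[
k_a=(h_a+H_a)\,\un_{B_{r_a}}\in C^{1,1}(\R^d).
\]
With $\psi=\K*(w-\Psi_a)$, our functional is
\[
\LL=\int_{\R^d}\Big[U(\rho)-U(\Psi_a)-k_a\,(\rho-\Psi_a)\Big]-\frac12\int|\nabla\psi|^2 .
\]
We use the notation of Proposition~\ref{prop:ineq} with $B=B_{r_a}$ and $\pi=(\beta-\beta_a)|y|^2/2+b\cdot y$. We also put
\[
\chi=\psi+\pi,\qquad\mu=p-k_a-\eta\chi,\qquad D=\int\rho\,|\nabla\mu|^2,\qquad E=\int_{\R^d\setminus B}\rho^m .
\]
Note that $\E=o(1)$ and $E=o(1)$. As $m<2$, it follows that $E^{1/m}=o(1)\sqrt E$.

\begin{lemma}[Dissipation]\label{lem:lyap}
If $u$ is $\delta$-close and $\delta$ is small, then
\begin{gather}
-CE^{1/m}\le A'\le-c\int_{|y|>R_2}|y|^{2-d}\rho,\label{mass}\\
c\,(\E+E)-C\eps^2\le\LL\le C(\E+E)^{1/m},\qquad\E\le C(D+E+\eps^2),\label{equiv}\\
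\LL'\le-c\,(D+E)+H_a\,a'+C\eps^2 .\label{diss}
\end{gather}
At times when $\eps>0$ we have moreover
\begin{equation}\label{diss2}
\LL'\le-c\,\LL+C\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1 - The mass.} We have $A'=\int\rho^m\Delta\zeta+\int\rho\,\nabla V\cdot\nabla\zeta$. For $|y|\ge R_1$ the radial derivative of $V$ lies between $c|y|$ and $C|y|$. As $\Delta\zeta\le0$ and $|y|^{2-d}$ belongs to $L^{n+1}(\R^d\setminus B_1)$, we obtain \eqref{mass}.

\step{Step 2 - Static bounds.} The function $w-\Psi_a-g=w\un_{\R^d\setminus B}$ has bounded support and $L^m$-norm at most $E^{1/m}$. Together with \eqref{orth}, this gives
\[
\Lambda\le\eps+CE^{1/m},\qquad\|\nabla\psi-\nabla\K*g\|_2\le CE^{1/m},\qquad D_B\le2D+CE^{2/m}.
\]
Next, $H_a\int\zeta(\rho-\Psi_a)=H_a\eps=0$. We may therefore replace $k_a$ by $k_a-H_a\zeta$ in $\LL$, and find
\[
\LL=\E+\frac E{m-1}+\int_{B\setminus B_{R_a}}|h_a|\,\rho+H_a\int_{\R^d\setminus B}\zeta\rho-\frac12\int|\nabla\psi|^2 .
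\]
Now \eqref{equiv} follows from Proposition~\ref{prop:ineq} and the H\"older inequality. If $\eps>0$, then $a=M_2$ and the third and fourth terms vanish. In that case $\LL\le C(D+E+\eps^2)$, so that \eqref{diss2} is a consequence of \eqref{diss}.

Put $N^2=D+E+\eps^2$. By Proposition~\ref{prop:ineq} we have $\|w-\Psi_a\|_2+|\beta-\beta_a|+|b|\le CN$. As $n+1<2d/(d-2)$, the Sobolev inequality yields
\begin{equation}\label{chi}
\|\nabla(\eta\chi)\|_{n+1}\le CN .
\end{equation}

\step{Step 3 - Proof of \eqref{diss}.} By \eqref{orth}, $\int\eta\,\pi\,\partial_s\rho=0$. Hence $\LL'=\int\mu\,\partial_s\rho+a'\,\partial_a\LL$. Since $k_a-p(\Psi_a)=H_a$ on the support of $\Psi_a$ and $\int\partial_a\Psi_a=1$,
\[
\partial_a\LL=H_a-\int\partial_ak_a\,(\rho-\Psi_a)+\int\psi\,\partial_a\Psi_a=H_a+O(N).
\]
By \eqref{mass}, $a'\,\partial_a\LL\le H_a\,a'+CNE^{1/m}$.

The velocity in \eqref{mod} is $\nabla(V-p)=-\nabla\mu+\mathbf r+\nabla\phi_e$, where
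\[
\mathbf r=\nabla(h_a-k_a)+\nabla\big((1-\eta)\chi\big).
\]
The field $\mathbf r$ is continuous and vanishes in $B$. Outside $B$ we have $k_a=0$ and $\dv\mathbf r=d\beta_a+o(1)$. Therefore
\[
\int\mu\,\partial_s\rho=-D-\int\rho^m\dv\mathbf r-\int\rho\,\nabla(\eta\chi)\cdot\mathbf r+\int\rho\,\nabla\mu\cdot\nabla\phi_e .
\]
The linear growth of $\mathbf r$ is harmless in the integration by parts: the corresponding term is the derivative of the factor in $\int\rho^m=\lambda^{d-2}\int u^m$.

The second term on the right is at most $-cE$. The third is at most $CNE^{1/m}$, by \eqref{chi}. The last one is at most $\frac12D+\frac12\int\rho|\nabla\phi_e|^2$. In $B$ we have $|\nabla\phi_e|\le CE^{1/m}$. Outside $B$ we have $\rho=o(1)$, and $\|\nabla\phi_e\|_2^2\le CE$ by \eqref{vhls}. So $\int\rho|\nabla\phi_e|^2=o(1)E$. As $NE^{1/m}=o(1)N^2$, \eqref{diss} follows.
\end{proof}

\subsection{Is the collapse stable?}

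\begin{proposition}[Trapping]\label{prop:trap}
Let $a_0\in(M_c,M_2]$ and let $\delta>0$ be small. There is $\kappa>0$ with the following property. If $u$ is $\kappa$-close for $s\in[0,1]$, then it is $\delta$-close up to the time $T$, and it collapses self-similarly with mass $\lim_{s\to\infty}a(s)=a_0+o(1)$.
\end{proposition}

\begin{proof}
{\bf Step 1 - The solution stays close.} Consider the largest interval $[0,s_*)$ on which $u$ is $\delta$-close. In this step, ``small'' means tending to zero with $\kappa$. Initially $|A-a_0|$, $\eps$ and $|\LL|$ are small. By \eqref{mass}, $A$ is non-increasing. So $\eps$ stays small, and it is positive on an initial interval (possibly empty) and zero afterwards.

While $\eps>0$ we have $a=M_2$, and $\LL$ stays small by \eqref{diss2}. If $\eps=0$ from the time $s_1$ on, then \eqref{equiv} and \eqref{diss} give, for $s\ge s_1$,
\begin{equation}\label{barrier}
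\LL(s)\ge0,\qquad\LL(s)+c\int_{s_1}^s(D+E)+\int_{a(s)}^{a(s_1)}H_{\tilde a}\dd\tilde a\le\LL(s_1).
\end{equation}
As $H$ is continuous and positive on $(M_c,M_2)$, the difference $a(s)-a_0$ stays small. In both cases $\E+E$ is small by \eqref{equiv}. The H\"older bound of Lemma~\ref{lem:mod} then shows that $\|\rho-\Psi_{a_0}\|_\infty$ is small on $[0,s_*)$. If $\kappa$ is small enough, this and (P1) imply that $s_*=\infty$. Since $\beta\ge\beta_{a_0}/2$, the scale $\lambda$ tends to zero in finite time $t$, and this time is $T$.

\step{Step 2 - The excess $\eps$ tends to zero.} By \eqref{mass}, the function $\Gamma=\int_{|y|>R_2}|y|^{2-d}\rho$ is integrable in $s$. The last two terms in \eqref{locen} are at most $C\Gamma$, and $\F_\eta$ is bounded. So $D_\eta$ is integrable as well. Take $s_k\to\infty$ along which $D_\eta+\Gamma\to0$, the parameters $(\beta,b)$ converge, and $\rho$ converges locally uniformly. The limit $\bar\rho$ is supported in $\overline B_{R_2}$ and is a stationary solution to \eqref{mod} with the limiting parameters. Integrating the identity $\nabla\bar\rho^m=\bar\rho\,\nabla\bar V$ and using $\int y\bar\rho=0$, we see that the limit of $b$ is zero. If $\lim\eps>0$, then $a_0$ is close to $M_2$ and $\int\bar\rho\ge\lim A>M_2$. For small $\delta$ this contradicts Lemma~\ref{lem:beyond}.

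\step{Step 3 - Convergence.} If $\eps$ is always positive, \eqref{diss2} and Step 2 give $\limsup\LL\le0$. Otherwise \eqref{barrier} and \eqref{equiv} show that $\E+E$ is integrable. Then $\LL$ tends to zero along a sequence, and so $\LL\to0$ by monotonicity. In both cases $\E+E\to0$. By the H\"older bound, $\rho\to\Psi_a$ uniformly, where now $a=\lim a(s)$.

From \eqref{par} and \eqref{vir} we get $b\to0$ and $\beta\to\beta_a$. Hence $\lambda^d\sim\beta_a\ell^d$, and $X$ has a limit $x_*$ with $|X-x_*|\le\int_s^\infty|b|\lambda\dd s=o(\lambda)$ as $s\to\infty$. This is \eqref{conv}.
\end{proof}

\begin{theorem}[Stability of self-similar collapse]\label{thm:stab}
The set $\OO$ is open in $\XX$, and the map $u_0\mapsto(T,x_*,a)$ is continuous on $\OO$.
\end{theorem}

\begin{proof}
Let $u_0\in\OO$ have collapsing mass $a_0$. Let $\delta$ be small and $\kappa$ as in Proposition~\ref{prop:trap}. By \eqref{conv}, $u$ is $\kappa/2$-close on $[t_0,T)$ for $t_0$ close to $T$, and $s\to\infty$ as $t\to T$. By (P3), the solution $\tilde u$ starting from a nearby datum is $\kappa$-close on an interval which starts at $t_0$ and has length one in the time $s$. So it collapses self-similarly with mass $a_0+o(1)$. Moreover $\tilde\beta\ge\beta_{a_0}/2$ and $|\tilde b|\le1$, which gives
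\[
\tilde T-t_0\le C\tilde\lambda(t_0)^d,\qquad|\tilde x_*-\tilde X(t_0)|\le C\tilde\lambda(t_0).
\]
Since $\delta$ and $T-t_0$ are arbitrarily small, continuity follows.
\end{proof}

\subsection{Is the mass quantised?}

Every value $a\in(M_c,M_2]$ occurs, by \eqref{ss}, and by Theorem~\ref{thm:stab} there are open sets of data whose collapsing mass is arbitrarily close to it. The largest value plays a special role.

\begin{theorem}[Quantisation at the second critical mass]\label{thm:quant}
For all small $\tau>0$, every solution starting in a neighbourhood of $(1+\tau)\Psi_{M_2}$ in $\XX$ collapses self-similarly with mass exactly $M_2$.
\end{theorem}

\begin{proof}
Let $a_0=M_2$ and fix a large constant $K$. We claim that, for small $\delta$, the conditions
\begin{equation}\label{cone}
\eps>0,\qquad\LL<K\eps^2
\end{equation}
are preserved as long as $u$ is $\delta$-close. Indeed, while they hold, $E\le C_K\eps^2$ by \eqref{equiv}, so that
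\begin{equation}\label{slow}
0\ge\eps'\ge-C_K\,\eps^{2/m}=-o(1)\,\eps .
\end{equation}
Thus $\eps$ cannot reach zero. At a time when $\LL=K\eps^2$, \eqref{diss2} gives $(\LL-K\eps^2)'\le(-cK+C+o(1))\eps^2<0$. This proves the claim.

Now let $u_0=(1+\tau)\Psi_{M_2}$. At $s=0$ we have $\rho=(1+\tau)\lambda^d\Psi_{M_2}(\lambda\,\cdot)$ with $\lambda^2=1+\tau$. So $\eps=\tau M_2$, $E=0$ and $\LL\le\E\le C\tau^2$, and \eqref{cone} holds if $K$ is large.

Extended by $u_0$ for $t<0$, the solution solves a porous medium equation whose drift is the bounded field $\nabla p(u_0)$ for $t<0$. Hence (P2) applies up to $t=0$, and the convergence in (P3) as $\tau\to0$ is uniform up to $t=0$. The solution starting from $\Psi_{M_2}$ is self-similar. Therefore, for small $\tau$, $u$ is $\kappa/2$-close for $s\in[0,3]$ and satisfies \eqref{cone} there. By (P3), nearby solutions are $\kappa$-close and satisfy \eqref{cone} on an interval of length one in $s$. By Proposition~\ref{prop:trap} and the claim, they collapse self-similarly, and $a(s)=M_2$ from then on.
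\end{proof}

By \eqref{slow}, the excess mass of these solutions decays no faster than $s^{1-d}$, that is, than $|\log(T-t)|^{1-d}$. We show next that the approach to a profile of mass $a<M_2$ is much faster.

\section{Collapse of mass less than $M_2$}\label{sec:moat}

In this section $a_0\in[M_c,M_2)$, the value $M_c$ being allowed. We fix radii
\[
R_{a_0}<R_1<R_2<R_3<R_4<r_{a_0}
\]
and $c_0>0$ such that $-h_{a_0}'\ge2c_0$ on $[R_1,R_4]$ and $(d-2)\beta_{a_0}(R_2-R_1)\le c_0/2$. The radius $R_2$ can be taken arbitrarily close to $R_{a_0}$. The cut-off $\eta$ now equals $1$ on $B_{R_3}$ and is supported in $\overline B_{R_4}$. We take $\partial_r\eta$ proportional to $(r-R_3)^3(R_4-r)^3$ in between, so that $|\Delta\eta|\le C|\nabla\eta|^{2/3}$.

Fix $T_1\ge1$. After a scaling and a translation in time, we consider solutions defined on $(-t_0,T)$ for some $t_0>0$, and satisfying the following assumption.

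\begin{itemize}
\item[(H)] $u$ blows up at $T<\infty$, it is $\delta$-close on $[0,T)$, and $\lambda\le\lambda(0)=1$ on that interval. Moreover, either $T\le T_1$, or $\int_{|y|>R_2}\rho\le\delta$ on $[0,T)$.
\end{itemize}

\subsection{What is left outside the core?}

\begin{lemma}[Bound on the exterior]\label{lem:ext}
If {\rm(H)} holds and $\delta$ is small, then $u\le1$ on $\{|x-X(t)|\ge R_2\lambda(t)\}$ for $t\in[0,T)$.
\end{lemma}

\begin{proof}
We choose three small parameters in the order $\gamma$, $P_0$, $\delta$. Let $r=|x-X(t)|=\lambda|y|$ and $R'=(R_1+R_2)/2$. On $\{|y|\ge R_1\}$ we compare the pressure $p(u)$ with
\[
\bar p=P+S(\xi),
\]
where
\[
P=P_0\,e^{\min\{t,T_1\}}(1+e^{-r}),\qquad\xi=\gamma\lambda^{2-d}(R'-|y|),\qquad S(\xi)=P_0\log\big(1+e^{\xi/P_0}\big).
\]
For small $\delta$ we have $p(u)<\bar p$ at $t=0$ and on $\{|y|=R_1\}$. The same is true for large $|x|$, locally uniformly in time, by (P2). Suppose that there is a first point of contact. By (P4), $\mathcal N\bar p\le0$ at this point, time derivatives being taken from the left.

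Up to the time of contact, $u\le CP_0^n\le1$ for $|y|\ge R_2$. By \eqref{field} and \eqref{par}, the field generated by this part of $u$ and the velocity $\dot X=-b\lambda^{1-d}$ are both at most $CP_0$ in modulus.

We have $0<S'<1$, $S\le CS'(P_0+\xi_+)$ and $(P_0+\xi_+)S''\le CS'$. Also $\Delta\xi\le0$, $|\nabla\xi|=\gamma\lambda^{1-d}$, $\Delta P\le CP_0$ and $P_0+\xi_+\le C\gamma\lambda^{2-d}$. Using $\lambda\le1$ and $(d-2)(n+1)=2d-2$, we infer from \eqref{pres} that
\begin{equation}\label{sup}
\mathcal N\bar p\ge\DD P-CP_0^2+S'(\xi)\big(\DD\xi-C\gamma^2\lambda^{2-2d}\big),
\end{equation}
where
\[
\DD\xi=\gamma\lambda^{2-2d}\big[(d-2)\beta(R'-|y|)-\partial_{|y|}V\big].
\]
For $R_1\le|y|\le R_2$ the bracket is at least $c_0$, so that the last term of \eqref{sup} is non-negative if $\gamma$ is small. For $|y|\ge R_2$ this term is at least $-C_\gamma|\xi|^{n+1}e^{-|\xi|/P_0}\ge-C_\gamma P_0^2$.

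The field generated by the part of $u$ in $\{|y|<R_2\}$ has an inward radial component of at least $c\,r^{1-d}$ on $\{|y|\ge R_1\}$. Hence
\[
\mathcal N\bar p\ge P_0\,\un_{\{t\le T_1\}}+c\,P_0\,e^{-r}r^{1-d}-C_\gamma P_0^2 .
\]
For small $P_0$ this is positive if $t\le T_1$ or if $r\le R_2+2$.

There remains the case where $t>T_1$ and $r>R_2+2$ at the point of contact $(t,x)$. The second alternative in (H) then holds. On $[t-1,t]\times B_1(x)$ the density is at most $1$, the drift is bounded, and the mass is at most $\delta$. By (P2), $p(u)(t,x)<P_0$ if $\delta$ is small. So there is no contact, and the lemma follows.
\end{proof}

\subsection{How fast is the convergence?}

\begin{proposition}[Convergence with a rate]\label{prop:rate}
If {\rm(H)} holds and $\delta$ is small, then $u$ collapses self-similarly with a mass $a\in(M_c,M_2)$. The norm in \eqref{conv} is $O((T-t)^\vartheta)$ for some $\vartheta>0$.
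\end{proposition}

\begin{proof}
{\bf Step 1 - Integrable errors.} Blow-up means that $\lambda\to0$ as $t\to T$. As $\beta$ is bounded, $s\to\infty$. By Lemma~\ref{lem:ext}, $\rho\le\omega:=\lambda^d$ outside $B_{R_2}$, and $\int_s^\infty\omega=T-t$. By \eqref{field} and the log-Lipschitz estimate for Newtonian fields,
\[
\|\nabla\phi_e\|_\infty^2\le C\omega^m\le C\omega,\qquad\osc_{\supp\eta}\nabla\phi_e\le C\omega\log(e/\omega).
\]
So \eqref{locen} becomes
\begin{equation}\label{en5}
\F_\eta'\le-\tfrac12D_\eta+C\omega,
\end{equation}
and $D_\eta$ is integrable. The mass $A=\int w$ satisfies $A'=\int\rho^m\Delta\eta+\int\rho\,\nabla V\cdot\nabla\eta$. Hence $|A'|\le C\omega$, and $A$ has a limit $a=a_0+o(1)<M_2$, with $|A-a|\le C(T-t)$.

\step{Step 2 - The limit mass exceeds $M_c$.} As $\nabla V\cdot\nabla\eta\ge c_0|\nabla\eta|$, the Young inequality gives
\[
A'\ge\int\Big(c_0\,\rho\,|\nabla\eta|-C\rho^m|\nabla\eta|^{2/3}\Big)\ge-C\omega^{3m-2}\ge-C\omega^2 .
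\]
Let $\bar\omega(t)=\sup_{[t,T)}\omega$. Integrating, we get $A\le a+C\bar\omega$. Assume that $a\le M_c$. Then \eqref{vhls} yields $\F_\eta\ge\F[w]\ge-C\bar\omega$, and by \eqref{par}
\[
-\frac{\dd\omega}{\dd t}=d\beta\le C\,\bar\omega\log(e/\bar\omega).
\]
Since $\omega\to0$ as $t\to T$, it follows that $\bar\omega(t)\le C\int_t^T\bar\omega\log(e/\bar\omega)$. By the Osgood lemma $\bar\omega\equiv0$, which is absurd. Thus $a>M_c$.

\step{Step 3 - Convergence.} We apply Proposition~\ref{prop:ineq} with this constant $a$, with $B=B_{R_3}$ and with $\pi=(\beta-\beta_a)|y|^2/2+b\cdot y$. Here $\Lambda\le C(\omega+T-t)$ and $D_B\le2D_\eta+C\omega$, so that
\begin{equation}\label{loj}
\|g\|_2^2+\E+\int_{B\setminus B_{R_a}}(R_3-|y|)^2\rho\le C\,(D_\eta+\omega+T-t).
\end{equation}
As $D_\eta$ is integrable and $\rho$ is uniformly H\"older continuous on $B$, we deduce that $\rho\to\Psi_a$ uniformly. Then $\F_\eta\to\F[\Psi_a]$ and $\beta\to\beta_a>0$. Consequently $\omega$ and $T-t$ are comparable, and both are bounded above and below by decaying exponentials in $s$.

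\step{Step 4 - The rate.} As $\K*\Psi_a-h_a\in\PP$, expanding the free energy gives
\[
\F_\eta-\F[\Psi_a]=\E+\int_{B\setminus B_{R_a}}|h_a|\,\rho-\frac12\|\nabla\K*g\|_2^2+O(\Lambda+\omega).
\]
Since $\rho\le\omega$ outside $B_{R_2}$, \eqref{loj} bounds this from above by $C(D_\eta+\omega)$. Let $Y(s)=\int_s^\infty D_\eta$. Integrating \eqref{en5} from $s$ to infinity, we obtain $Y\le-CY'+C\omega$. So $Y$ decays exponentially.

By \eqref{loj} and the H\"older bound, $\|\rho-\Psi_a\|_\infty$ decays exponentially too, and so do $b$ and $\beta-\beta_a$, by \eqref{par}. Therefore $\lambda^d=\beta_a\ell^d\big(1+O((T-t)^\vartheta)\big)$ and $|X-x_*|\le C\lambda\,(T-t)^\vartheta$ for some $x_*$ and some $\vartheta>0$. As $\Psi_a$ is Lipschitz continuous, the proof is complete.
\end{proof}

\begin{theorem}[Rate and final state]\label{thm:rate}
Let $u$ collapse self-similarly with mass $a<M_2$. Then the norm in \eqref{conv} is $O((T-t)^\vartheta)$ for some $\vartheta>0$. If $B_{R'}$ contains the support of $\Phi_a$, then $u$ is bounded on $\{|x-x_*|\ge R'\ell(t),\ 0\le t<T\}$. In particular,
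\[
\mu_T=a\,\delta_{x_*}+u_*\qquad\mbox{with }u_*\in L^1\cap L^\infty(\R^d).
\]
\end{theorem}

\begin{proof}
Take $a_0=a$, and $R_2$ close enough to $R_a$ for the given $R'$. By \eqref{conv}, $u$ is $\delta$-close near $T$, with $\beta\ge\beta_a/2$. Hence (H) holds, with $T_1=1+2/(d\beta_a)$, after rescaling at a time close to $T$. We conclude by Lemma~\ref{lem:ext}, Proposition~\ref{prop:rate} and Lemma~\ref{lem:atom}.
\end{proof}

\subsection{Slightly super-critical masses}

\begin{theorem}[Universality near the critical mass]\label{thm:near}
There is $M_1\in(M_c,M_2)$ such that every solution with $u_0\in\XX$, $M<M_1$ and $T<\infty$ collapses self-similarly with a mass $a\in(M_c,M]$. The conclusions of Theorem~{\rm\ref{thm:rate}} apply to it.
\end{theorem}

\begin{proof}
Let $a_0=M_c$ and $N(t)=\|u(t)\|_\infty$. We call a time $t$ \emph{good} if $N\le2N(t)$ on $[t-1/N(t),t]$.

\step{Step 1 - Closeness at good times.} We claim that, for each $\kappa>0$, the following holds if $M_1$ is close enough to $M_c$: at all good times close to $T$, some rescaled translate of $u(t)$ is within $\kappa$ of $\Psi_{M_c}$ in $L^1\cap L^\infty$.

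Recall that $N(t)\ge1/(T-t)$. Rescaling $u(t)$ so that its maximum is $1$ multiplies its free energy, which is at most $\F[u_0]$, by $N(t)^{1-m}$. If the claim were false, we would thus find functions $v_k$, at distance at least $\kappa$ from $\Psi_{M_c}$ after any rescaling and translation, such that
\[
v_k(0)=\|v_k\|_\infty=1,\qquad\limsup\|v_k\|_1\le M_c,\qquad\limsup\F[v_k]\le0 .
\]
They are uniformly H\"older continuous by (P2), so a subsequence converges locally uniformly to some $v\ne0$. By the Brezis-Lieb lemma, and because $\K*v$ vanishes at infinity, $\F[v_k]-\F[v]-\F[v_k-v]\to0$. Moreover $\limsup\|v_k-v\|_1\le M_c-\|v\|_1$. By \eqref{vhls}, $\F[v_k-v]\ge0$ for large $k$, so that $\F[v]\le0$. Hence $v$ has mass $M_c$ and is a translate of a dilate of $\Psi_{M_c}$. Then $v_k\to v$ in $L^1$, and also uniformly, a contradiction.

\step{Step 2 - Closeness at all late times.} Let $\delta$ be as in Proposition~\ref{prop:rate}, and let $\kappa\ll\delta$. Choose $t_0$ close to $T$ with $N\le N(t_0)$ on $[0,t_0]$. This time is good. Suppose that $\|\rho-\Psi_{M_c}\|_1+\|\rho-\Psi_{M_c}\|_\infty$ reaches the value $\delta$ for the first time at $t_1\in(t_0,T)$. On $[t_0,t_1]$ we have $N=(\Psi_{M_c}(0)+o(1))\lambda^{-d}$ and $\frac{\dd}{\dd t}\lambda^d=o(1)$. Together with the choice of $t_0$, this shows that $t_1$ is good. By Step 1 and the uniqueness of the modulation parameters, the distance at $t_1$ is less than $\delta$, a contradiction.

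Thus $u$ is $\delta$-close on $[t_0,T)$, and $\int_{|y|>R_2}\rho\le\delta$ there. As $\lambda\to0$, it attains its maximum over $[t_0,T)$. After rescaling at that time, (H) holds, and Proposition~\ref{prop:rate} applies.
\end{proof}

\section{Radially non-increasing solutions}\label{sec:rad}

Radially non-increasing data give radially non-increasing solutions, see \cite[Section~4]{KY} and (P3). Their mass function $Q(t,r)=\int_{B_r}u(t)$ solves
\begin{equation}\label{Q}
\partial_tQ=\sigma_dr^{d-1}\partial_ru^m+Q\,u .
\end{equation}
Let $\bar u$ be the self-similar solution \eqref{ss} with mass $\bar a\in(M_c,\min\{M,M_2\}]$ and blow-up time $\bar T$. Let $\bar Q$ be its mass function, and $Z=Q-\bar Q$. We say that $Z(t)$ is \emph{ordered} if there are no radii $r_1<r_2$ with $Z(t,r_1)>0>Z(t,r_2)$.

\begin{lemma}[Comparison]\label{lem:sturm}
Let $0\le t_0<t_1<\min\{T,\bar T\}$. If $Z(t_0)\ge0$, then $Z(t_1)\ge0$. If $Z(t_0)$ is ordered, then so is $Z(t_1)$.
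\end{lemma}

\begin{proof}
We show that every connected component of $\{Z>0\}$ or of $\{Z<0\}$ in $[t_0,t_1]\times[0,\infty)$ meets $\{t=t_0\}$. Both claims follow, because two disjoint paths from the top to the bottom of the strip cannot cross.

As $r\to\infty$, $Z\to M-\bar a\ge0$ uniformly in $t$. If $M>\bar a$, an unbounded component therefore meets $\{t=t_0\}$. So, on a component which does not, $e^{-Kt}|Z|$ attains a positive maximum; here we fix $K>\sup u$. At the maximum point $\partial_rZ=0$, that is, $u=\bar u$. If this common value is zero, then $Z=M-\bar a>0$ for all larger $r$, and the component is unbounded, which is excluded. If it is positive, \eqref{Q} holds classically near that point and gives $\partial_t|Z|\le u|Z|<K|Z|$ there. This is impossible at a maximum.
\end{proof}

\begin{theorem}[Radially non-increasing data]\label{thm:rad}
Every radially non-increasing $u_0\in\XX$ of mass $M>M_c$ belongs to $\OO$. Assume in addition that $\{u_0>0\}$ is a ball, in which $u_0^{m-1}$ is of class $C^2$ and $\Delta u_0^{m-1}$ is radially non-increasing. Then the collapsing mass is
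\[
a=\min\{M,M_2\}.
\]
\end{theorem}

The additional assumption is satisfied by the multiples of the characteristic function of a ball, and by the Barenblatt profiles $(c_1-c_2|x|^2)_+^{1/(m-1)}$.

\begin{proof}
{\bf Step 1 - Blow-up and its rate.} If $\bar a<M$ and $\bar T$ is large, then $Z(0)\ge0$. By Lemma~\ref{lem:sturm}, $T\le\bar T<\infty$; this is the argument of \cite{BK}.

Now take $\bar a$ close to $M_c$ and any $\bar T<T$. By Proposition~\ref{prop:prof}, the support of $\bar u(0)$ is a ball whose radius $\bar r$ is as small as we wish, uniformly in $\bar T$. On $(0,\bar r]$ we have $\bar Q(0,r)\ge\bar a\,(r/\bar r)^d>Q(0,r)$, and $Z(0)$ is non-decreasing beyond $\bar r$. So $Z(0)$ is ordered, and so is $Z(t)$ for $t<\bar T$. If $u(t,0)>\bar u(t,0)$ at some time, then $Z(t)$ is positive near $r=0$, hence non-negative everywhere. This forces $T\le\bar T$, a contradiction. Letting $\bar T\to T$, we get
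\[
\|u(t)\|_\infty=u(t,0)\le\Phi_{\bar a}(0)\,\ell(t)^{-d}.
\]

\step{Step 2 - Limits in self-similar variables.} Take $\lambda=\ell$ and $X=0$. Then $\rho$ solves \eqref{mod} with $\beta=1$ and $b=0$, it is bounded, and $\rho(s,0)\ge d$. By (P2), for every sequence $s_k\to\infty$, a subsequence of $\rho(s_k+\cdot)$ converges locally uniformly to a bounded, non-zero solution $\bar\rho$ defined for all $s\in\R$. Apply \eqref{atom} to $\chi(x/(L\ell(t)))$, with $\chi$ a cut-off function, and let $L\to\infty$. This shows that $\bar\rho(s)$ has mass $a:=\mu_T(\{0\})$ for all $s$.

By \eqref{Q}, $\partial_tQ\le M\sigma_d^{-1}r^{1-d}\partial_rQ$. So $Q$ is non-increasing along the curves $r^d=r_0^d+M\ell(t)^d/\sigma_d$, $r_0>0$. Letting $r_0\to0$, we see that $\rho(s)$ has mass at least $a$ in the ball $\{|y|^d\le M/\sigma_d\}$. Hence $\bar\rho(s)$ is supported in this ball.

The functional $\F[\bar\rho]-\frac12\int|y|^2\bar\rho$ is therefore bounded, and its derivative is $-\int\bar\rho\,|\nabla(\bar p-\bar V)|^2$. Along suitable sequences $s\to\pm\infty$, $\bar\rho$ thus converges to profiles with parameter $1$ and mass $a$. By Proposition~\ref{prop:prof}, $a\in(M_c,M_2]$ and both limits are $\Phi_a$. So the functional is constant, the dissipation vanishes, and $\bar\rho\equiv\Phi_a$. This proves \eqref{conv} locally uniformly, and then uniformly by monotonicity in $|y|$.

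\step{Step 3 - The value of $a$.} Under the additional assumption, take $\bar a=\min\{M,M_2\}$ and $\bar T=T$. We claim that $Z(0)$ is ordered. If not, since $Z(0,0)=0\le Z(0,\infty)$, the difference of the pressures $p(u_0)-p(\bar u(0))$ takes successively a positive, a negative and a positive value. It then has a positive local maximum at some $r'\ge0$ and a negative local minimum at some $r''>r'$. Both points lie in the positivity sets of $u_0$ and of $\bar u(0)$. By \eqref{ode}, $\Delta p(\bar u(0))$ is strictly increasing there. Hence
\[
\Delta p(u_0)(r')\le\Delta p(\bar u(0))(r')<\Delta p(\bar u(0))(r'')\le\Delta p(u_0)(r''),
\]
contrary to the assumption.

So $Z(t)$ is ordered for all $t<T$. We know that $a\le\bar a$. If $a<\bar a$, then $\Phi_a(0)>\Phi_{\bar a}(0)$ by Proposition~\ref{prop:prof}. By \eqref{conv}, for $t$ close to $T$ the function $Z(t)$ is then positive near $r=0$, and negative at $r=L\ell(t)$ for a large fixed $L$. This contradiction shows that $a=\bar a$.
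\end{proof}

\end{document}
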